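\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Penrose Inequality for Graphs with Arbitrary Horizons]{The Penrose Inequality for Graphs with Arbitrary Horizons and a Minkowski Inequality in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the ADM mass of an asymptotically flat graph with nonnegative scalar curvature is at least the sum of the masses of its horizons, in all dimensions and with no assumption on their shape. Equality holds only for the Schwarzschild graph, every larger value of the mass occurs, and the inequality fails for hypersurfaces that are only almost graphs. The main step is a proof, by optimal transport, of the sharp Minkowski inequality for all closed embedded hypersurfaces of $\mathbb R^n$ with nonnegative scalar curvature.
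\end{abstract}

\maketitle

\section{Introduction}

By the positive mass theorem of Schoen and Yau \cite{SY} and Witten \cite{Wi}, nonnegative scalar curvature forces the ADM mass $m$ of an asymptotically flat manifold $M^n$ to be nonnegative. If $M^n$ is bounded by an area outer minimizing minimal hypersurface $\Sigma$, the Riemannian Penrose inequality improves this to
\begin{equation}\label{rpi}
 m\geq \frac12\left(\frac{|\Sigma|}{\omega_{n-1}}\right)^{\frac{n-2}{n-1}},
\end{equation}
where $\omega_{n-1}$ is the area of the unit sphere $S^{n-1}$. This is due to Huisken and Ilmanen \cite{HI} and Bray \cite{Br} for $n=3$, to Bray and Lee \cite{BL} for $n\leq7$, and to Bi and Zhu \cite{BZ} in all dimensions.

Lam \cite{Lam} found that more is true when $M^n$ is a graph in $\mathbb R^{n+1}$ and the components of $\Sigma$ are convex: the mass is then at least the \emph{sum} of the quantities in \eqref{rpi} over the components. Convexity enters his proof through the Minkowski inequality
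\begin{equation}\label{mink}
 \int_\Sigma H_0\geq (n-1)\,\omega_{n-1}^{\frac1{n-1}}\,|\Sigma|^{\frac{n-2}{n-1}}
\end{equation}
for the mean curvature $H_0$ of a closed hypersurface $\Sigma\subset\mathbb R^n$. As noted by Huang and Wu \cite{HW2}, it can therefore be replaced by other conditions under which \eqref{mink} is known. The main ones are that $\Sigma$ is mean convex and star-shaped (Guan and Li \cite{GL}), or outer minimizing in $\mathbb R^n$ (Huisken; see \cite{FS,AFM}). Under such conditions, and with a further assumption at infinity when $n=3,4$, Huang and Wu characterized the case of equality in \eqref{rpi} for graphs; see also \cite{dLG}.

For $n=3$, inequality \eqref{mink} has just been proved for all closed embedded surfaces, with $|H_0|$ in place of $H_0$, by Li and Li \cite{LL}, Fogagnolo and Mazzieri \cite{FM}, and Luo and Wei \cite{LW}. For $n\geq4$ the mean convex case is open \cite{FM}. Even for hypersurfaces with nonnegative scalar curvature, where Chang and Wang \cite{CW} obtained \eqref{mink} with a smaller constant, the sharp inequality has to our knowledge been known only under global assumptions such as those above, spiral star-shapedness \cite{Li}, or rotational symmetry \cite{SW}.

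Two questions remain about Lam's inequality. Does it hold for every graph with nonnegative scalar curvature? And is the sum the best lower bound when there are several horizons? We show that both answers are yes. The horizons of such a graph turn out to have nonnegative scalar curvature themselves, and we prove \eqref{mink} for all hypersurfaces of this kind. We first fix the setting.

\begin{definition}\label{def}
Let $n\geq3$, and let $\Omega\subset\mathbb R^n$ be a nonempty bounded open set with smooth boundary $\Sigma$ and connected complement. Let $f$ be continuous on $\mathbb R^n\backslash\Omega$, smooth on $\mathbb R^n\backslash\overline\Omega$, and constant on each of the components $\Sigma_1,\dots,\Sigma_k$ of $\Sigma$, with $|\nabla f(x)|\to\infty$ as $x\to\Sigma$. We call the graph $(M^n,g)$ of $f$ an {\bf asymptotically flat graph with horizons} $\Sigma_1,\dots,\Sigma_k$ if it is a smooth hypersurface with boundary, its scalar curvature $R$ is integrable, and
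\[
 |\nabla f|+|x||D^2f|+|x|^2|D^3f|=O(|x|^{-p/2})
\]
for some $p>(n-2)/2$. The {\bf mass of the horizon} $\Sigma_i$ is
\[
 m_i=\frac12\left(\frac{|\Sigma_i|}{\omega_{n-1}}\right)^{\frac{n-2}{n-1}}.
\]
\end{definition}

The model is the Schwarzschild graph of mass $m>0$, given by the radial function with $f'(r)^2=2m/(r^{n-2}-2m)$. In general, Lam's formula \cite[Theorem 6]{Lam} expresses the ADM mass as
\begin{equation}\label{lam}
 2(n-1)\omega_{n-1}\,m=\int_\Sigma H_0+\int_{M^n}\frac{R}{\sqrt{1+|\nabla f|^2}}\,dV_g.
\end{equation}

\begin{theorem}[Penrose inequality for graphs]\label{pi}
Let $(M^n,g)$ be an asymptotically flat graph with horizons $\Sigma_1,\dots,\Sigma_k$ and ADM mass $m$. If $R\geq0$ in a neighborhood of $\partial M$, then
\[
 m\geq\sum_{i=1}^k m_i+\frac1{2(n-1)\omega_{n-1}}\int_{M^n}\frac{R}{\sqrt{1+|\nabla f|^2}}\,dV_g.
\]
If $R\geq0$ everywhere, then $m\geq\sum_i m_i$, with equality if and only if $k=1$ and $M^n$ is congruent to a Schwarzschild graph.
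\end{theorem}

Our next theorem shows that there is no other relation between the mass and the areas of the horizons.

\begin{theorem}\label{sharp}
Let $n\geq3$ and $k\geq1$, and let $m_1,\dots,m_k$ and $m$ be positive numbers with $m>\sum_i m_i$. Then there is an asymptotically flat graph with $R\geq0$ and ADM mass $m$ that has exactly $k$ horizons, of masses $m_1,\dots,m_k$.
\end{theorem}

The inequality $m\geq\sum_i m_i$ is stronger than \eqref{rpi} when $k\geq2$, and it does not extend to hypersurfaces that are nearly graphs.

\begin{theorem}\label{nongraph}
For every $n\geq3$ and $\delta>0$ there is a connected embedded hypersurface $M^n\subset\mathbb R^{n+1}$ with $R\geq0$ and the following properties. Outside a compact set it is a Schwarzschild graph of mass $m$. Its unit normal $N$ satisfies $N_{n+1}>-\delta$. Its boundary is compact, minimal and area outer minimizing, and the masses of the boundary components satisfy $\sum_i m_i>m$.
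\end{theorem}

We now state the Euclidean inequality behind Theorem \ref{pi}. Put $\tau_4=1$, and for $n\geq5$ define $\tau_n\in(0,1)$ by
\[
 \tau_n\left(1+\frac{\tau_n}3\right)^{n-2}=2,
\]
so that $\tau_n=O(n^{-1}\log n)$. Let $A$ be the second fundamental form of $\Sigma$ with respect to the outward normal $\nu$, so that $H_0=\tr A$, and let $\|A\|$ be the largest absolute value of a principal curvature.

\begin{theorem}[Minkowski inequality for closed hypersurfaces]\label{main}
Let $n\geq4$, and let $\Sigma$ be the smooth boundary of a nonempty bounded open set $\Omega\subset\mathbb R^n$. Then
\[
 \int_\Sigma\max\{|H_0|,\tau_n\|A\|\}\geq(n-1)\,\omega_{n-1}^{\frac1{n-1}}\,|\Sigma|^{\frac{n-2}{n-1}},
\]
with equality if and only if $\Omega$ is a ball.
\end{theorem}

The scalar curvature of $\Sigma$ is $R_\Sigma=H_0^2-|A|^2$, so $R_\Sigma\geq0$ implies $\|A\|\leq|H_0|$. Hence we have:

\begin{corollary}\label{cor}
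Let $n\geq4$. If $H_0\geq0$ and $R_\Sigma\geq0$, or more generally if $\tau_n\|A\|\leq H_0$, then \eqref{mink} holds, with equality only for a round sphere.
\end{corollary}

\begin{remark}
The integrand in Theorem \ref{main} is at most the sum of the absolute values of the principal curvatures. So the sharp inequality for the integral of this sum, which Glaudo \cite{Gl} proved for $C^1$ small perturbations of a ball, holds for all smooth bounded domains.
\end{remark}

\section{Minkowski Inequality for Hypersurfaces of $\mathbb R^n$}

Optimal transport has been applied to isoperimetric problems for submanifolds by Castillon \cite{Ca}, Chang and Wang \cite{CW}, and Brendle and Eichmair \cite{BE}, the last in a new proof of Brendle's inequality \cite{Bre}. We follow \cite{BE} in working with a semiconvex potential $u$ on $\Sigma$ and applying the arithmetic-geometric mean inequality to its Hessian. There are two new points. We replace $\Delta u$ by the divergence of a nonlinear function of $\nabla u$, and we use the fact that $\Sigma$ bounds a domain to control the points whose mass is split by the transport.

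Throughout this section $n\geq4$ and $\tau=\tau_n$, and we rescale so that $|\Sigma|=\omega_{n-1}$. Kantorovich duality \cite[Theorem 5.10]{Vi} for the cost $-x\cdot\xi$ provides a continuous function $h$ on $S^{n-1}$ with the following property. For $x\in\mathbb R^n$ let
\[
 \Phi(x)=\max_{\xi\in S^{n-1}}\big(x\cdot\xi-h(\xi)\big),
\]
and let $\Gamma(x)$ be the set of maximizers. Then there is a measure on $\Sigma\times S^{n-1}$, whose marginals are the two area measures, that is concentrated on the closed set $\{(x,\xi):\xi\in\Gamma(x)\}$. In particular,
\begin{equation}\label{transport}
 |E|\leq|\Gamma(E)|\qquad\text{for every compact }E\subset\Sigma.
\end{equation}

The function $\Phi$ is $1$-Lipschitz. The restriction of $x\cdot\xi$ to $\Sigma$ has Hessian $-(\xi\cdot\nu)A$, so $u=\Phi|_\Sigma$ is semiconvex. By Alexandrov's theorem, $u$ has a gradient $\nabla u$ and a Hessian $\nabla^2u$ at almost every $x\in\Sigma$. At such a point write
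\[
 \nabla u=(\sin\theta)\,\eta,\qquad \theta\in[0,\pi/2],
\]
with $\eta$ a unit tangent vector, and put
\[
 \xi_\pm=\nabla u\pm(\cos\theta)\,\nu,\qquad P_\pm=\nabla^2u\pm(\cos\theta)A.
\]
If $\xi\in\Gamma(x)$, then $y\mapsto u(y)-y\cdot\xi$ has a minimum on $\Sigma$ at $x$. Therefore
\begin{equation}\label{contact}
 \Gamma(x)\subset\{\xi_+,\xi_-\},\qquad\text{and}\quad P_\pm\geq0\ \text{ whenever }\ \xi_\pm\in\Gamma(x).
\end{equation}
Finally, define
\[
 J_\pm=\frac{|\det P_\pm|}{\cos\theta}\ \text{ if }\theta<\frac\pi2,\qquad
 J_\pm=\big|A(\eta,\eta)\det(\nabla^2u|_{\eta^\perp})\big|\ \text{ if }\theta=\frac\pi2.
\]

\begin{lemma}\label{jac}
At almost every $x\in\Sigma$ there is a choice of sign for which $\xi_\pm\in\Gamma(x)$ and $J_\pm\geq(1+\cos\theta)/2$.
\end{lemma}

\begin{proof}
The field $\nabla u$ has bounded variation. Hence, outside a set of arbitrarily small measure, it agrees with a $C^1$ tangent field whose covariant derivative there is $\nabla^2u$ \cite[Chapter 6]{EG}. Up to a null set, $\Sigma$ is thus a countable union of compact sets on each of which $\xi_\pm$ are restrictions of $C^1$ maps and one of the following holds at every point: $\theta=\pi/2$; or $\theta<\pi/2$ and $\Gamma=\{\xi_+\}$; or $\theta<\pi/2$ and $\Gamma=\{\xi_-\}$; or $\theta<\pi/2$ and $\Gamma=\{\xi_+,\xi_-\}$. Let $E$ be any compact subset of one of these sets.

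Almost everywhere on $E$, the Jacobian of $\xi_\pm$ is $J_\pm$. Indeed, if $\theta<\pi/2$, the tangential part of $d\xi_\pm$ is $P_\pm$, and the orthogonal projection $\xi_\pm^\perp\to T_x\Sigma$ has Jacobian $\cos\theta$. If $\theta=\pi/2$, differentiating $|\nabla u|^2=1$ at a density point of $E$ gives $\nabla^2u(\eta)=0$, and the claim follows from $d\xi_\pm(v)=\nabla^2u(v)-A(v,\eta)\nu$. By the area formula,
\begin{equation}\label{area}
 |\xi_\pm(E)|\leq\int_EJ_\pm.
\end{equation}
In the first three cases $\Gamma$ is single valued. Since $E$ is arbitrary, \eqref{transport} and \eqref{area} show that the corresponding Jacobian is at least $1$ almost everywhere.

In the fourth case we follow the rays $\Psi(x,t)=x+t\xi_-(x)$, for $x\in E$ and $t>0$. If $y=\Psi(x,t)$, then $\Phi(y)\geq\Phi(x)+t$. So every $\xi\in\Gamma(y)$ satisfies
\[
 \Phi(x)\geq x\cdot\xi-h(\xi)=\Phi(y)-t\,\xi_-(x)\cdot\xi\geq\Phi(x)+t\big(1-\xi_-(x)\cdot\xi\big),
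\]
which means that $\Gamma(y)=\{\xi_-(x)\}$. As $\Gamma$ is two valued on $E$, the open rays do not meet $E$. Moreover $\Psi$ is injective: two rays through the same point have the same direction, and neither can pass through the starting point of the other. If $\Pi:T_x\Sigma\to\xi_-^\perp$ is the orthogonal projection, then $\Pi^*d\xi_-=P_-\geq0$, and so the Jacobian of $\Psi$ is
\begin{equation}\label{expand}
 |\det(\Pi+t\,d\xi_-)|=\frac{\det(\Pi^*\Pi+tP_-)}{\cos\theta}\geq\cos\theta.
\end{equation}

On $E$ the product $\xi_-\cdot\nu=-\cos\theta$ is negative and bounded away from zero, so $\Psi(E\times(0,t_0])\subset\Omega$ for some $t_0>0$. Since $\Omega$ is bounded, each ray meets $\Sigma$ again, at a first time $t(x)>t_0$ that is lower semicontinuous in $x$. The set $E'=\Sigma\cap\Psi(E\times[t_0,\infty))$ is compact and disjoint from $E$, and $\Gamma(E')\subset\xi_-(E)$. For $\varepsilon<t_0$, the $\varepsilon$-neighborhood of $E'$ in $\mathbb R^n$ contains the image under $\Psi$ of $\{(x,t):|t-t(x)|<\varepsilon\}$. By \eqref{expand} its volume is at least $2\varepsilon\int_E\cos\theta$. Since $E'$ is a compact subset of a smooth hypersurface, this volume is also at most $2\varepsilon(|E'|+o(1))$ as $\varepsilon\to0$. Thus $|E'|\geq\int_E\cos\theta$, and \eqref{transport} and \eqref{area} give
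\[
 \int_E(1+\cos\theta)\leq|E\cup E'|\leq|\xi_+(E)\cup\xi_-(E)|\leq\int_E(J_++J_-).
\]
Hence $J_++J_-\geq1+\cos\theta$ almost everywhere in this case.
\end{proof}

Now put
\[
 a(\theta)=1-\tau+\frac{\tau}{\cos\theta},\qquad b(\theta)=1-\tau+\frac{\tau\theta}{\sin\theta},
\]
with $b(0)=1$, and define
\[
 Lu=a(\theta)\,\nabla^2u(\eta,\eta)+b(\theta)\tr(\nabla^2u|_{\eta^\perp}),
\]
omitting the first term where $\theta=\pi/2$. For smooth functions with gradient of length less than one, this expression is a divergence. For $u$ we have the following substitute.

\begin{lemma}\label{div}
The function $Lu$ is bounded below, and $\int_\Sigma Lu\leq0$.
\end{lemma}

\begin{proof}
The function
\[
 G(p)=\frac{1-\tau}2|p|^2+\tau\int_0^{|p|}\arcsin t\,dt
\]
is smooth, convex and rotationally symmetric on the open unit ball of $\mathbb R^{n-1}$. Where $|p|=\sin\theta$, its Hessian has the eigenvalue $a(\theta)$ in the direction of $p$ and the eigenvalue $b(\theta)$ on $p^\perp$. If $v$ is smooth on $\Sigma$ and $|\nabla v|<1$, then
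\[
 \int_\Sigma\tr\big(D^2G(\nabla v)\nabla^2v\big)=\int_\Sigma\dv\big(DG(\nabla v)\big)=0.
\]
Fix $\varepsilon\in(0,1)$. Mollifying $(1-\varepsilon)u$ in charts, we obtain smooth functions $v_j$ with $|\nabla v_j|\leq1-\varepsilon/2$ and Hessians bounded below, whose gradients and Hessians converge almost everywhere to those of $(1-\varepsilon)u$. Fatou's lemma gives
\[
 \int_\Sigma\tr\big(D^2G((1-\varepsilon)\nabla u)\nabla^2u\big)\leq0.
\]
By \eqref{contact}, $\nabla^2u\geq-(\cos\theta)\|A\|$. The two eigenvalues of $D^2G((1-\varepsilon)\nabla u)$ are at most $1/\cos\theta$ and $\pi/2$, so these integrands are bounded below uniformly in $\varepsilon$. Their lower limit as $\varepsilon\to0$ is at least $Lu$, because $\nabla^2u\geq0$ where $\theta=\pi/2$. The same bounds show that $Lu$ is bounded below, and a second application of Fatou's lemma finishes the proof.
\end{proof}

The constant $\tau_n$ was chosen to make the next lemma true.

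\begin{lemma}\label{calc}
For $0<\theta\leq\pi/2$,
\[
 \big((1-\tau)\cos\theta+\tau\big)\,b(\theta)^{n-2}\,\frac{1+\cos\theta}2>1.
\]
\end{lemma}

\begin{proof}
For $n=4$ the left side is $\big(\theta/(2\sin(\theta/2))\big)^2$. For $n\geq5$ let $z=1-\cos\theta$. The function $\theta-3\sin\theta/(2+\cos\theta)$ has derivative $(1-\cos\theta)^2/(2+\cos\theta)^2$, so $\theta/\sin\theta>3/(3-z)\geq1+z/3$. The left side therefore exceeds
\[
 \big(1-(1-\tau)z\big)\Big(1+\frac{\tau z}3\Big)^{n-2}\Big(1-\frac z2\Big).
\]
The logarithm of this expression is concave on $[0,1]$ and vanishes at both endpoints, so it is nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Lambda=\max\{|H_0|,\tau\|A\|\}$. We claim that almost everywhere
\begin{equation}\label{pointwise}
 Lu+\Lambda\geq n-1,\qquad\text{with strict inequality where }\theta>0.
\end{equation}
Choose the sign given by Lemma \ref{jac}, and write $P=P_\pm\geq0$ and $J=J_\pm$.

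Suppose first that $\theta<\pi/2$. Let $B$ be the endomorphism of $T_x\Sigma$ with eigenvalue $a(\theta)$ on $\eta$ and $b(\theta)$ on $\eta^\perp$. By Lemmas \ref{jac} and \ref{calc},
\[
 \det(BP)=\big((1-\tau)\cos\theta+\tau\big)\,b(\theta)^{n-2}J\geq1,
\]
strictly if $\theta>0$. The eigenvalues of $BP$ are nonnegative, so the arithmetic-geometric mean inequality gives
\[
 n-1\leq\tr(BP)=Lu\pm(\cos\theta)\tr(BA).
\]
Since $\tr(A|_{\eta^\perp})=H_0-A(\eta,\eta)$, we have
\[
 (\cos\theta)\tr(BA)=\big((1-\tau)\cos\theta+\tau\theta\cot\theta\big)H_0+(1-\theta\cot\theta)\,\tau A(\eta,\eta).
\]
As $\cos\theta\leq\theta\cot\theta\leq1$, the absolute value of the right side is at most $\Lambda$. This proves \eqref{pointwise} for $\theta<\pi/2$. If $\theta=\pi/2$, then $\nabla^2u\geq0$, and in the same way
\[
 Lu+\tau|A(\eta,\eta)|\geq(n-1)\big(\tau\,b(\pi/2)^{n-2}J\big)^{\frac1{n-1}}>n-1.
\]

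Integrating \eqref{pointwise} and using Lemma \ref{div}, we obtain $\int_\Sigma\Lambda\geq(n-1)\omega_{n-1}$. With our normalization, this is the desired inequality.

If equality holds, then $\theta=0$ almost everywhere, so $u$ is locally constant and $\Lambda=n-1$ almost everywhere. At almost every point, $P=\pm A$ is then nonnegative with $\det P\geq1$ and $\tr P\leq n-1$, and hence is the identity. Every component of $\Sigma$ is therefore a unit sphere, and there is only one because $|\Sigma|=\omega_{n-1}$. Conversely, balls give equality.
\end{proof}

\section{Penrose Inequality for Graphs with Arbitrary Horizons}

Let $M^n$ be as in Definition \ref{def}. Denote by $N$ its upward unit normal, by $\mathrm{II}=-dN$ its second fundamental form, and by $H_M=\tr\mathrm{II}$ its mean curvature. The Gauss equation reads $R=H_M^2-|\mathrm{II}|^2$. Huang and Wu \cite{HW1,HW2} proved that $H_M$ does not change sign when $R\geq0$ on all of $M^n$. The next lemma uses the sign of $R$ only near the horizon. Like their proof, it rests on Sard's theorem for the Gauss map.

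\begin{lemma}\label{horizon}
If $R\geq0$ near the boundary component of $M^n$ over $\Sigma_i$, then $H_0\geq0$ and $R_\Sigma\geq0$ on $\Sigma_i$.
\end{lemma}

\begin{proof}
We identify $\Sigma_i$ with this boundary component. Along it $M^n$ is vertical, and after replacing $f$ by $-f$ if necessary, the inward conormal is $e_{n+1}$. Then $N=-\nu$ on $\Sigma_i$. Differentiating along $\Sigma_i$ shows that $\mathrm{II}$ is block diagonal there, with blocks $A$ and $\kappa=\mathrm{II}(e_{n+1},e_{n+1})$. The function $N_{n+1}$ vanishes on $\Sigma_i$ and is positive in the interior of $M^n$, so $\kappa\leq0$. On $\Sigma_i$ we thus have
\begin{equation}\label{gauss}
 R=R_\Sigma+2\kappa H_0,\qquad\kappa\leq0,
\end{equation}
and it suffices to prove that $H_0\geq0$.

Where $R\geq0$ we have $|\mathrm{II}|\leq|H_M|$. In particular, at a point of $\Sigma_i$ where $H_0=H_M-\kappa$ is not zero, $H_M$ is not zero and has the sign of $H_0$. Suppose that $H_0(x_1)<0$. Since $\Sigma_i$ is compact, there is also a point with $H_0(x_2)>0$. Choose a collar $\Sigma_i\times[0,\varepsilon]$ in $M^n$ on which $R\geq0$, so thin that $H_M<0$ on $\{x_1\}\times[0,\varepsilon]$ and $H_M>0$ on $\{x_2\}\times[0,\varepsilon]$.

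Let $c>0$ be a regular value of $N_{n+1}$ that is smaller than its minimum on $\Sigma_i\times\{\varepsilon\}$. The set $\{N_{n+1}=c\}$ is a closed hypersurface in the collar, and its mod $2$ intersection number with a segment $\{x\}\times[0,\varepsilon]$ is $1$. These segments are all homotopic, so some component of $\{N_{n+1}=c\}$ meets every one of them. On this component $dN\neq0$, and hence $H_M\neq0$. But the component is connected and contains points where $H_M$ has either sign, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pi}]
For $n\geq4$, Lemma \ref{horizon} and Corollary \ref{cor} give
\[
 \int_{\Sigma_i}H_0\geq2(n-1)\omega_{n-1}\,m_i,
\]
with equality only if $\Sigma_i$ is a round sphere. For $n=3$ the surface $\Sigma_i$ has nonnegative Gauss curvature, so it is convex \cite{CL}, and the same conclusion is Minkowski's classical theorem \cite[Chapter 7]{Sc}. Both inequalities of the theorem now follow from \eqref{lam}.

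Schwarzschild graphs give equality. Conversely, suppose that $R\geq0$ and $m=\sum_im_i$. Then $R\equiv0$ and $\Sigma_1$ is a round sphere, of radius $\rho$ say. We may assume that it is centered at the origin, that $f=0$ on $\Sigma_1$, and that $f>0$ nearby. Let $f_0$ define the Schwarzschild graph with the same horizon. This graph and its mirror image in $\{x_{n+1}=0\}$ form a real analytic hypersurface. Its principal curvatures are $\lambda>0$, with multiplicity $n-1$, and $-(n-2)\lambda/2$, so that $H_Mg-\mathrm{II}$ is positive definite on it. As observed in \cite{HW2}, this says that the equation $R=0$ is elliptic there.

By \eqref{gauss}, $\kappa=-(n-2)/(2\rho)$ along $\Sigma_1$, so $M^n$ and the graph of $f_0$ agree to second order along $\Sigma_1$. Near $\Sigma_1$, the union of $M^n$ and the graph of $-f_0$ is therefore a $C^{2,1}$ hypersurface which solves the analytic elliptic equation $R=0$. It is analytic by Schauder theory and \cite{Mo}, and so $f=f_0$ near $\Sigma_1$.

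Let $W$ be the interior of $\{f=f_0\}$ in $\mathbb R^n\backslash\overline\Omega$. At a limit point of $W$ in $\mathbb R^n\backslash\overline\Omega$, the two functions agree to second order. The equation is then elliptic at $f$ near this point, so $f$ is analytic there and the point belongs to $W$. By connectedness, $f=f_0$ everywhere. Since $|\nabla f_0|$ is bounded away from $\Sigma_1$, there is no other horizon.
\end{proof}

\section{Graphs with Prescribed Mass and Horizon Areas}

An increasing radial function $f$ is determined up to a constant by its mass function
\[
 \mu(r)=\frac{r^{n-2}f'^2}{2(1+f'^2)},
\]
which can be any smooth function with $0<2\mu<r^{n-2}$. A direct computation gives
\begin{equation}\label{radial}
 g=\frac{dr^2}{1-2\mu r^{2-n}}+r^2g_{S^{n-1}},\qquad R=\frac{2(n-1)\mu'}{r^{n-1}}.
\end{equation}
Where $\mu$ is constant, the graph is Schwarzschild of mass $\mu$. We will place Schwarzschild horizons far apart and join them by a graph of small slope.

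To leading order, the scalar curvature of such a graph is $Q[u]=(\Delta u)^2-|D^2u|^2$. Call $u$ \emph{admissible} if $\Delta u>0$ and $Q[u]>0$. The Hessians of admissible functions form a convex cone $\mathcal C$, which is preserved by adding nonnegative matrices, and $\sqrt Q$ is superadditive on $\overline{\mathcal C}$. We use three standard facts.
\begin{enumerate}
\item[(a)] On a bounded domain, if $D^2u\in\overline{\mathcal C}$ and $Q[u]\geq Q[v]$, then $u-v$ attains its maximum on the boundary. Indeed, an interior maximum of $u+\varepsilon|x|^2-v$ would give $Q[v]>Q[u]$.
\item[(b)] If $\psi$ is smooth and positive on the closed unit ball $\overline B_1$, then $Q[u]=\psi$ has an admissible solution $u\in C^\infty(\overline B_1)$ that vanishes on $\partial B_1$ \cite{CNS}.
\item[(c)] If $u$ is smooth and admissible and $Q[u]$ is constant on $B_d(y)$, then $|\nabla u(y)|\leq C(n)\,d^{-1}\sup_{B_d(y)}|u|$ \cite[Theorem 3.2]{ChW}.
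\end{enumerate}
For a radial function $v$ with $v'>0$, put $q_v=r^{n-2}v'^2$. Then $Q[v]=(n-1)r^{1-n}q_v'$, and $v$ is admissible if and only if $q_v'>0$. We write $w(r)=\int_1^rt^{1-n/2}dt$, so that $q_w=1$ and $Q[w]=0$.

\begin{lemma}\label{glue}
Let $m>\sum_im_i$. There are balls $B_\rho(p_1),\dots,B_\rho(p_k)$ with disjoint closures in $B_1$, and a smooth admissible function $U$ on $K=\overline B_1\backslash\bigcup_iB_\rho(p_i)$, with the following property. Near each boundary sphere of $K$, $U$ is an increasing function of the distance to the center of that sphere, with $q_U>2m_i$ near $\partial B_\rho(p_i)$ and $q_U<2m$ near $\partial B_1$.
\end{lemma}

\begin{proof}
Choose positive numbers with
\[
 2m_i<a_i^2<\alpha_i^2,\qquad\sum_i\alpha_i^2<\beta^2<b^2<2m.
\]
Since $w(1/2)<0$, there is $\varepsilon\in(0,1/4)$ with $\beta w(1/2-2\varepsilon)>b\,w(1/2)$. Fix disjoint balls $B_{2d}(p_i)\subset B_\varepsilon$. For $0<s<d/2$, let $\psi_i\geq0$ be smooth, radial about $p_i$, positive at $p_i$ and supported in $B_s(p_i)$, with integral $(n-1)\omega_{n-1}\alpha_i^2$. Let $u_i$ be the increasing radial solution of $Q[u_i]=\psi_i$ that equals $\alpha_iw(|x-p_i|)$ outside $B_s(p_i)$. Let $u$ be the solution given by (b) for $\psi=s+\sum_i\psi_i$.

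We first estimate $u$ near $p_i$. By superadditivity and (a),
\[
 0\geq u\geq\sum_j\big(u_j-\alpha_jw(2)\big)+\sqrt s\,(|x|^2-1).
\]
By (c), the restriction of $u$ to $\partial B_d(p_i)$ therefore has a Lipschitz constant $C$, for the Euclidean distance, that does not depend on $s$. Let $x\mapsto x^*$ be the reflection in a hyperplane through $p_i$. On either half of $B_d(p_i)$ the function $|x-x^*|$ is affine, and $\psi(x^*)=\psi(x)$. So (a) gives $u(x)\leq u(x^*)+C|x-x^*|$ in $B_d(p_i)$. Hence the oscillation of $u$ on $\partial B_r(p_i)$ is at most $2Cr$ for $r\leq d$. Applying (a) to $u-u_i$ on $B_{2\rho}(p_i)$, where $s\leq\rho\leq d/2$, we get
\begin{equation}\label{inner}
\begin{split}
 \min_{\partial B_{2\rho}(p_i)}u-\max_{\partial B_\rho(p_i)}u&\geq\alpha_i\big(w(2\rho)-w(\rho)\big)-4C\rho\\
 &>a_i\big(w(2\rho)-w(\rho)\big).
\end{split}
\end{equation}
The last inequality holds for small $\rho$, because $w(2\rho)-w(\rho)$ is a positive multiple of $\rho^{2-n/2}$. Fix such a $\rho$, and then fix $s$ so small that also $\int_{B_1}\psi<(n-1)\omega_{n-1}\beta^2$.

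Next we estimate $u$ near $\partial B_1$. Let $t=1/2-2\varepsilon$. If $u\leq\beta w(t)$ on $\partial B_t$, then (a) gives $u\leq\beta w$ on $B_1\backslash B_t$, so $\partial_ru\geq\beta$ on $\partial B_1$. This contradicts the identity $\int_{B_1}Q[u]=(n-1)\int_{\partial B_1}(\partial_ru)^2$. Hence $u(y)>\beta w(t)$ for some $y\in\partial B_t$. For any $x\in\partial B_{1/2}$, the hyperplane bisecting $x$ and $y$ is at distance at least $(|x|-|y|)/2=\varepsilon$ from the origin. On the cap of $B_1$ that it cuts off, $\psi$ takes its minimum value $s$. By (a), the reflection of $u$ is at most $u$ on this cap, and so $u(y)\leq u(x)$. Therefore
\begin{equation}\label{outer}
 \min_{\partial B_{1/2}}u>b\,w(1/2).
\end{equation}

Now take an increasing radial function $v_i$ about $p_i$ with $q_{v_i}'>0$ and $2m_i<q_{v_i}<a_i^2$ on $[\rho,2\rho]$. By \eqref{inner}, after adding a constant we have $v_i>u$ on $\partial B_\rho(p_i)$ and $v_i<u$ on $\partial B_{2\rho}(p_i)$. Likewise, take an increasing radial function $v_0$ about the origin with $q_{v_0}'>0$ and $b^2<q_{v_0}<2m$ on $[1/2,1]$. By \eqref{outer} we can arrange that $v_0<u$ on $\partial B_{1/2}$ and $v_0>u$ on $\partial B_1$. On each of these $k+1$ annuli let
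\[
 U=\tfrac12\big(u+v_i+\chi(u-v_i)\big),
\]
where $\chi$ is smooth and convex and equals the absolute value outside a small neighborhood of $0$. Elsewhere let $U=u$. The Hessian of $U$ is a convex combination of $D^2u$ and $D^2v_i$ plus a nonnegative matrix, so $U$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
For large $\ell$ define $f(x)=\ell^{2-n/2}U(x/\ell)$ on $\ell K$. Then $\nabla f=\ell^{1-n/2}\nabla U$ and $D^2f=\ell^{-n/2}D^2U$, so the Gauss equation gives
\[
 R=\ell^{-n}\big(Q[U]+O(\ell^{2-n})\big)>0.
\]
Near each boundary sphere $f$ is radial, with $2\mu=q_U+O(\ell^{2-n})$, and $\mu'>0$ by \eqref{radial}. For large $\ell$ we thus have $\mu>m_i$ near the $i$th inner sphere and $\mu<m$ near the outer one.

Extend $\mu$ into the $i$th ball as a smooth nondecreasing function that equals $m_i$ for $r\leq\ell\rho/2$. Extend it outside $B_\ell$ as a smooth nondecreasing function that equals $m$ for large $r$. For large $\ell$, the condition $2\mu<r^{n-2}$ holds down to $r=(2m_i)^{1/(n-2)}$ in the $i$th ball, and everywhere outside $B_\ell$. The resulting graph has $R\geq0$ by \eqref{radial}. It is Schwarzschild of mass $m_i$ near its $i$th horizon and Schwarzschild of mass $m$ near infinity.
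\end{proof}

\section{Hypersurfaces That Are Not Graphs}

For Theorem \ref{nongraph} we start from a round star and turn most of its matter into small black holes, using the construction of Einstein and Straus \cite{ES}.

\begin{proof}[Proof of Theorem \ref{nongraph}]
Fix $0<t<\min\{\delta,1/2\}$, and let $Z$ be the cap of the lower unit hemisphere that lies over $B_t$. Its mass function is $r^n/2$, and $|Z|>\omega_{n-1}t^n/n$. Choose $m$ with
\[
 \frac{t^n}2<m<\min\Big\{t^n,\frac{n|Z|}{2\omega_{n-1}}\Big\}.
\]
Extend $Z$ to an entire radial graph $M_0$ whose mass function is nondecreasing and eventually equal to $m$.

A geodesic ball in $Z$ whose boundary has Euclidean radius $s$ has volume $(1+O(s^2))\omega_{n-1}s^n/n$. By Vitali's covering theorem, for any small $s_0$ there are finitely many disjoint closed geodesic balls $D_i$ in the interior of $Z$, with boundary radii $s_i\leq s_0$, such that $\sum_is_i^n/2>m$. Choose $m_i$ with $(s_i/2)^n<2m_i<s_i^n$ and $\sum_im_i>m$. Put $\rho_i=(2m_i)^{1/(n-2)}$, which is at most $s_i/4$ when $s_0$ is small.

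Regard $D_i$ as a radial graph over its tangent plane at its center. Replace it by a radial graph over $\rho_i\leq r\leq s_i$ whose mass function is nondecreasing, equals $m_i$ for $r\leq s_i/2$, and equals $r^n/2$ near $s_i$. This produces a smooth hypersurface $M^n$ with $R\geq0$, whose boundary components are minimal and have masses $m_i$. The new piece lies in the cone over $D_i$ with vertex at the center of the sphere. These cones meet neither one another nor $M_0\backslash Z$, except at the vertex, so $M^n$ is embedded. On the new piece $N$ makes an angle of at most $\pi/2$ with the normal at the center of $D_i$, so $N_{n+1}\geq-t>-\delta$.

It remains to show that $\partial M$ is area outer minimizing. Below, $C$ denotes constants that do not depend on $s_0$ or on the balls. Let $Y_i$ be the annulus $s_i/2\leq r\leq s_i$ in the $i$th piece, and let $M'$ be $M^n$ with the regions $r<s_i/2$ removed. By \eqref{radial}, $Y_i$ is uniformly bi-Lipschitz to the corresponding annulus in $D_i$. So by reflection, a cutoff and the Poincar\'e inequality, a Lipschitz function $\varphi$ on $Y_i$ extends to $D_i$ with $\int_{D_i}|\nabla\varphi|\leq C\int_{Y_i}|\nabla\varphi|$. The Sobolev inequality on $M_0$ then gives
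\begin{equation}\label{sob}
 \sum_i\int_{Y_i}|\varphi|\leq C\int_{M'}|\nabla\varphi|
\end{equation}
for all compactly supported Lipschitz functions $\varphi$ on $M^n$.

On the $i$th piece let $X=\zeta(r/s_i)(\rho_i/r)^{n-1}e_r$, where $e_r$ is the unit radial field and $\zeta$ is a fixed cutoff that equals $1$ on $[0,1/2]$ and $0$ near $1$. Let $X=0$ elsewhere. Then $X$ is the inward unit conormal on $\partial M$, while $|X|<1$ in the interior and $|X|\leq1/2$ on $M'$. Its divergence vanishes outside the annuli, and on $Y_i$ it satisfies $|\dv X|\leq C\rho_i^{n-1}s_i^{-n}\leq Cs_0$. If $\varphi=1$ on $\partial M$ and $s_0$ is small, then \eqref{sob} gives
\[
 |\partial M|=-\int_{M^n}\dv(\varphi X)\leq\int_{M^n}|X||\nabla\varphi|+Cs_0\int_{M'}|\nabla\varphi|\leq\int_{M^n}\max\{|X|,\tfrac34\}\,|\nabla\varphi|.
\]
Letting $\varphi$ approximate the indicator function of the enclosed region, we see that every other hypersurface enclosing $\partial M$ has larger area.
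\end{proof}

\section{Discussions}

Theorems \ref{pi} and \ref{sharp} determine all the values that $(m,|\Sigma_1|,\dots,|\Sigma_k|)$ can take for a graph with nonnegative scalar curvature. Either $m>\sum_im_i$, or $k=1$ and $m=m_1$, and all of these cases occur.

We have not proved the Minkowski inequality for all mean convex hypersurfaces when $n\geq4$. Corollary \ref{cor} covers those with $\|A\|\leq H_0/\tau_n$, a range that grows at least like $n/\log n$ and contains every horizon in Theorem \ref{pi}. The restriction comes from the term $\tau A(\eta,\eta)$ in the proof of Theorem \ref{main}. Taking $\tau=0$ removes this term, but then Lemma \ref{calc} is false, so the general case seems to require a further idea.

\begin{thebibliography}{99}

\bibitem{AFM} V. Agostiniani, M. Fogagnolo and L. Mazzieri, \emph{Minkowski inequalities via nonlinear potential theory}, Arch. Ration. Mech. Anal. \textbf{244} (2022), 51--85.

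\bibitem{BZ} Y. Bi and J. Zhu, \emph{Riemannian Penrose inequality in all dimensions}, arXiv:2605.00680.

\bibitem{Br} H. L. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001), 177--267.

\bibitem{BL} H. L. Bray and D. A. Lee, \emph{On the Riemannian Penrose inequality in dimensions less than eight}, Duke Math. J. \textbf{148} (2009), 81--106.

\bibitem{Bre} S. Brendle, \emph{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. \textbf{34} (2021), 595--603.

\bibitem{BE} S. Brendle and M. Eichmair, \emph{Proof of the Michael--Simon--Sobolev inequality using optimal transport}, J. Reine Angew. Math. \textbf{804} (2023), 1--10.

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. \textbf{155} (1985), 261--301.

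\bibitem{Ca} P. Castillon, \emph{Submanifolds, isoperimetric inequalities and optimal transportation}, J. Funct. Anal. \textbf{259} (2010), 79--103.

\bibitem{CW} S.-Y. A. Chang and Y. Wang, \emph{Inequalities for quermassintegrals on $k$-convex domains}, Adv. Math. \textbf{248} (2013), 335--377.

\bibitem{CL} S.-S. Chern and R. K. Lashof, \emph{On the total curvature of immersed manifolds, II}, Michigan Math. J. \textbf{5} (1958), 5--12.

\bibitem{ChW} K.-S. Chou and X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. \textbf{54} (2001), 1029--1064.

\bibitem{dLG} L. L. de Lima and F. Gir\~ao, \emph{A rigidity result for the graph case of the Penrose inequality}, arXiv:1205.1132.

\bibitem{ES} A. Einstein and E. G. Straus, \emph{The influence of the expansion of space on the gravitation fields surrounding the individual stars}, Rev. Modern Phys. \textbf{17} (1945), 120--124.

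\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{FM} M. Fogagnolo and L. Mazzieri, \emph{A sharp total mean curvature inequality in $\mathbb R^3$}, arXiv:2612.06586.

\bibitem{FS} A. Freire and F. Schwartz, \emph{Mass-capacity inequalities for conformally flat manifolds with boundary}, Comm. Partial Differential Equations \textbf{39} (2014), 98--119.

\bibitem{Gl} F. Glaudo, \emph{Minkowski inequality for nearly spherical domains}, arXiv:2109.04972.

\bibitem{GL} P. Guan and J. Li, \emph{The quermassintegral inequalities for $k$-convex starshaped domains}, Adv. Math. \textbf{221} (2009), 1725--1732.

\bibitem{HW1} L.-H. Huang and D. Wu, \emph{Hypersurfaces with nonnegative scalar curvature}, J. Differential Geom. \textbf{95} (2013), 249--278.

\bibitem{HW2} L.-H. Huang and D. Wu, \emph{The equality case of the Penrose inequality for asymptotically flat graphs}, Trans. Amer. Math. Soc. \textbf{367} (2015), 31--47.

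\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem{Lam} M.-K. G. Lam, \emph{The graph cases of the Riemannian positive mass and Penrose inequalities in all dimensions}, arXiv:1010.4256.

\bibitem{Li} J. Li, \emph{The quermassintegral inequalities for $k$-convex spiral-star-shaped domains}, arXiv:2610.35394.

\bibitem{LL} J. Li and X. Li, \emph{Minkowski inequality for surfaces}, arXiv:2612.06212.

\bibitem{LW} T. Luo and Y. Wei, \emph{Mean width and the Minkowski inequality for closed embedded surfaces}, arXiv:2612.11337.

\bibitem{Mo} C. B. Morrey, Jr., \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I}, Amer. J. Math. \textbf{80} (1958), 198--218.

\bibitem{Sc} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, 2014.

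\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. \textbf{65} (1979), 45--76.

\bibitem{SW} W. Sheng and Y. Wang, \emph{Alexandrov--Fenchel inequalities for closed axisymmetric hypersurfaces}, arXiv:2610.15311.

\bibitem{Vi} C. Villani, \emph{Optimal transport: old and new}, Springer, 2009.

\bibitem{Wi} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

\end{thebibliography}

\end{document}
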